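\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Solutions of the Navier--Stokes equations\\ with a Kolmogorov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ solve the forced Navier--Stokes equations on $\T^3$ with viscosity
$\nu$, mean dissipation rate $\eps$ and time averaged energy spectrum
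$E(\kappa)$. The theory of Kolmogorov and Obukhov predicts that $\eps$ stays
positive as $\nu\to0$, and that $E(\kappa)\simeq C_0\eps^{2/3}\kappa^{-5/3}$ up
to wavenumbers of order $\nu^{-3/4}$. We construct smooth, uniformly bounded,
time periodic solutions which behave in this way. Their forces converge
uniformly to a smooth force, $\eps$ has a positive limit, and
\[
  \int_\kappa^\infty E(\kappa')\,d\kappa'
  =(1+o(1))\,\tfrac32C_0\eps^{2/3}\kappa^{-2/3},
  \qquad 1\ll\kappa\le\nu^{-\gamma},
\]
for any given $\gamma<3/4$ and $C_0>0$. The two-thirds and four-fifths laws
hold on the same range. On a shorter range, still unbounded as $\nu\to0$, the
three laws hold with forces that converge in $C^\infty$. The solutions converge
strongly to a dissipative weak solution of the Euler equations which has a
smooth force and a Kolmogorov spectrum.
\end{abstract}

\section{Introduction}

The best known quantitative prediction about turbulence concerns the way in
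which kinetic energy is shared among wavenumbers. According to Kolmogorov
\cite{K41} and Obukhov \cite{Ob}, a fluid of small viscosity $\nu$ that is
stirred at unit scale dissipates energy at a mean rate $\eps$ which does not
vanish with $\nu$. This is the \emph{zeroth law}. Its mean energy spectrum
should then satisfy
\begin{equation}\label{K41}
  E(\kappa)\simeq C_0\eps^{2/3}\kappa^{-5/3},\qquad
  1\ll\kappa\ll\kappa_\nu:=(\eps/\nu^3)^{1/4}.
\end{equation}
Biryuk and Craig \cite{BC} proved bounds on Leray solutions which limit the
range on which \eqref{K41} can hold. Such bounds leave open the question that
motivates them, namely whether the Navier--Stokes equations have any solution
that behaves in this way.

Two lines of work come closest. The first concerns the zeroth law. Bru\`e and
De Lellis \cite{BD} obtained it on a finite time interval, with forces that
depend on $\nu$ and are bounded in $C^\alpha$, $\alpha<1$. Versions at or near
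the Onsager regularity are in \cite{BCCDS,CP}. Cheskidov \cite{Ch} found time
periodic solutions, with forces converging in $C_tL^2_x$, which attain the
scaling of the Doering--Foias bound \cite{DF}. In these constructions the force
itself drives a mixing flow at every scale. The second line concerns the
spectrum. Lundgren \cite{Lu} derived the exponent $5/3$ asymptotically for a
spiral vortex in an imposed strain, and Rowan \cite{Ro} has established the
Obukhov--Corrsin spectrum for a passive scalar in a synthetic random flow. We
know of no earlier solutions of the Navier--Stokes equations with bounded
forces for which the zeroth law and \eqref{K41} have both been proved.

In this paper we construct such solutions. Fix $C_0>0$ and $\gamma<3/4$. Along a
sequence $\nu\to0$ we find smooth solutions $u^\nu$ on $\T^3$, periodic in time
with period $2\pi$, with forces $f^\nu$, such that
\begin{equation}\label{intro1}
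  |u^\nu|\le C,\qquad f^\nu\to f\in C^\infty\ \text{uniformly},\qquad
  \nu\langle|\nabla u^\nu|^2\rangle\to\eps>0 ,
\end{equation}
and whose time averaged spectra satisfy
\begin{equation}\label{intro2}
  \int_\kappa^\infty E(\kappa')\,d\kappa'
  =(1+o(1))\,\tfrac32C_0\eps^{2/3}\kappa^{-2/3},\qquad
  1\ll\kappa\le\nu^{-\gamma}.
\end{equation}
This is Obukhov's integrated form of \eqref{K41}, and the exponent $3/4$ cannot
be increased. On the same range of scales the structure functions obey the
two-thirds and four-fifths laws,
\begin{equation}\label{intro3}
  S_2(r)=(1+o(1))\,c_2C_0(\eps r)^{2/3},\qquad
  S_3(r)=-(1+o(1))\,\tfrac45\eps r .
\end{equation}
The forces converge in $C^m$ if $\gamma<3/(2m+4)$, and in $C^\infty$ if the
range ends at $\nu^{-o(1)}$. In particular the laws of 1941, in their usual
formulation in which first $\nu\to0$ and then $\kappa\to\infty$ \cite{Fr}, all
hold for one family of solutions with uniformly smooth forces. That family
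converges strongly to a weak solution of the Euler equations which dissipates
the work done by a smooth force. The precise statements are Theorems
\ref{thm:full} and \ref{thm:smooth}. We do not obtain a force independent of
$\nu$, nor convergence in $C^\infty$ together with every $\gamma<3/4$.

As in \cite{BD}, the third velocity component is a passive scalar for a planar
flow. The new point is that the planar flow moves by its own inertia. It is a
uniform stream crossing many thin rows of travelling vortices, which act like
the grids of a wind tunnel. Each row is an exact Euler flow and is exponentially
localized. Rows of very different sizes can therefore be packed together at the
cost of a force bounded in $C^\infty$, and it remains only to replace their
viscous losses. The drift produced by a row, in the sense of Darwin \cite{Da},
shears the fluid that passes through it. A first group of rows carries the
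energy to high wavenumbers, and the distances between these rows determine the
spectrum. A second group, nested like a Cantor set, makes sure that the energy
is dissipated before it can accumulate at intermediate wavenumbers.

Several ingredients have a history. Vortex streets with finite cores are
constructed in \cite{Ga}, and tilted ones in \cite{JQW}. Alternating shears
with random phases go back to Pierrehumbert \cite{Pi}, and alternating shears
were used for anomalous dissipation in \cite{DEIJ}. The nested arrangement is
suggested by the dissipator of Hess-Childs and Rowan \cite{HR} and by the
iterated homogenization of Armstrong and Vicol \cite{AV}. Weak Euler flows that
dissipate a scalar were obtained by convex integration in \cite{BSW}. The
derivation of the four-fifths law is classical; see \cite{Fr,BCPW}.

In Section \ref{sec2} we construct the rows and estimate their action on a
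single Fourier mode, first without and then with viscosity. In Section
\ref{sec3} we state the theorems, assemble the flow and compute its spectrum.
The last section compares the scales of the construction with those of Taylor
and Kolmogorov.

\section{Estimates on transport through rows of vortices}\label{sec2}

We consider the equations
\begin{equation}\label{NS}
  \partial_tu+(u\cdot\nabla)u=-\nabla p+\nu\Delta u+f,\qquad\nabla\cdot u=0
\end{equation}
on $\T^3$, where $\T=\R/2\pi\Z$. Our solutions depend only on $t$ and on the
first two coordinates $(x,y)$. Writing $u=(v,\theta)$, the field $v$ solves the
planar equations, and $\theta$ solves
\begin{equation}\label{AD}
  \partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta
\end{equation}
with the third component of $f$ as a source. We take $\theta$ complex until the
end.

Throughout, $0<\delta\le1/100$ is fixed and $q=1-\delta$. Constants $C$ and
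$c>0$ may depend on $\delta$, and on the number of derivatives taken. They do
not depend on $\nu$ or on the parameters of a row. The symbol $O(\nu^\infty)$
means $O(\nu^j)$ for every $j$.

\subsection{A steady row of vortices}

\begin{proposition}\label{prop:row}
The Euler equations on the cylinder $(X,Y)\in\R\times\T$ have a smooth steady
solution $V=(\partial_Y\psi,-\partial_X\psi)$ with the following properties.
\begin{enumerate}
\item The function $\psi-(Y-X)$ is periodic in $Y$. As $X\to\pm\infty$ it
differs from a constant $c_\pm$ by $O(e^{-|X|})$, with all derivatives.
\item The vorticity is supported inside two disjoint topological discs, bounded
by regular closed streamlines. Outside the discs $\psi$ has exactly two
critical points, and they are nondegenerate saddles.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $z=X+iY$ and $G(z)=\log|\sinh(z/2)|$. Begin with the point vortices
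$\psi_*=Y-X+G(z-z_0)-G(z+z_0)$. The regular part of $2\partial_z\psi_*$ at
$z_0$ is
\[
  m(z_0)=-(1+i)-\tfrac12\coth z_0 ,
\]
which has a simple zero $z_*$. For $z_0=z_*$,
\[
  2\partial_z\psi_*=\tfrac12\coth z_*+\frac{\sinh z_*}{\cosh z-\cosh z_*}.
\]
This vanishes where $\cosh z=(2-\cosh^2z_*)/\cosh z_*$. The right side is not
$\pm1$, because $\cosh^2z_*=8i/(8i-1)$ is not real. Hence there are exactly two
critical points, and both are nondegenerate.

Next we smooth the vortices. Let $B$ be the unit disc. Let $\omega_0\ge0$ be
smooth, radial, of integral one, supported in $\frac12B$, and equal to a
positive constant near the origin. Set
\[
  \cN w(\zeta)=\int_B\log\frac{|\zeta-\zeta'|}{R}\,w(\zeta')\,d\zeta',
  \qquad\phi_0=\cN\omega_0 .
\]
The radial derivative $\phi_0'$ is positive away from the origin, so
$\omega_0=F(\phi_0)$ with $F$ smooth and zero above $\phi_0(1/2)$. For
$\phi\in C(\overline B)$ near $\phi_0$ and small $\rho$, define the odd function
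\[
  \psi(z)=Y-X+\int_B\bigl[G(z-z_0-\rho\zeta')-G(z+z_0+\rho\zeta')\bigr]
  F(\phi(\zeta'))\,d\zeta' .
\]
On $B$ we have
$\psi(z_0+\rho\zeta)=\mathrm{const}+\cN F(\phi)+\rho\mathcal H(\rho,z_0,\phi)$,
where $\mathcal H$ is smooth in its arguments, also at $\rho=0$, and
$\mathcal H(0,z_0,\phi_0)=\re(m(z_0)\zeta)$. If
\begin{equation}\label{ift}
  \phi=\cN F(\phi)+\rho\mathcal H ,
\end{equation}
then $\psi$ is smooth and $\Delta\psi$ is locally a function of $\psi$, so the
flow is steady. Substitute $\phi=\phi_0+\rho w$ in \eqref{ift} and divide by
$\rho$. The resulting equation is smooth at $\rho=0$, where it reads
\[
  \mathcal Lw:=w-\cN(F'(\phi_0)w)=\re(m(z_0)\zeta).
\]

The operator $\mathcal L$ is Fredholm of index zero. An element of its kernel
extends to a solution of $\Delta w=2\pi F'(\phi_0)w$ in the plane, which we
expand in angular modes. In mode one, the regular radial factors are the
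multiples of $\phi_0'$. In a higher mode, the quotient of the radial factor by
$\phi_0'$ vanishes at $0$ and at $\infty$, and is zero by the maximum principle.
In mode zero, the regular solution equals $A_1+A_2\log|\zeta|$ outside $B$, with
$(A_1,A_2)\ne0$ independent of $R$. It belongs to the kernel only if
$A_1=-A_2\log R$, and we choose $R$ to exclude this. Thus the kernel has
dimension two.

The range of $\mathcal L$ is orthogonal to $\partial_1\omega_0$ and
$\partial_2\omega_0$, and no nonzero linear function is. As $m'(z_*)\ne0$, the
derivative of the equation with respect to $(w,z_0)$ at $(0,z_*)$ is onto. The
implicit function theorem solves \eqref{ift} for small $\rho>0$. Property (1)
follows from the form of $G$. Property (2) follows because
$\nabla\psi\to\nabla\psi_*$ as $\rho\to0$, uniformly and with derivatives,
outside any neighborhood of $\pm z_*$.
\end{proof}

For large $L$ we restrict the flow to $|X|\le L$ and cut it off. That is, we
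replace $\psi$ by $Y-X+c_\pm$ for $\pm X\ge L-1$, interpolating on
$L-2\le|X|\le L-1$. The pressure equals $1-|V|^2/2$ outside the discs, so it
tends to zero at both ends and can be cut off too. The new field, still called
$V$, solves the Euler equations with a force that is $O(e^{-L})$ in each $C^m$.

The function $\psi$ is single valued modulo $2\pi$. Let $\Sigma\subset\T$ be the
set of its saddle values. We may assume that its values on the boundaries of the
discs are not in $\Sigma$. For a small fixed $\varrho_0>0$ put
\[
  \varrho=\min(\operatorname{dist}(\psi,\Sigma),\varrho_0)
  \ \text{ outside the discs},\qquad \varrho=\varrho_0\ \text{ inside them}.
\]
Let $\Omega$ be the union of the streamlines with $\varrho>0$ that cross from
$X=-L$ to $X=L$. On $\Omega$ let $\tau$ be the time elapsed since $X=-L$, and
write the total crossing time as $2L+d(\psi)$.

\begin{lemma}\label{lem:stream}
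The set $\Omega$ is open and closed in $\{\varrho>0\}$, and it contains one
streamline for each value of $\psi$ outside $\Sigma$. For $\eta<\varrho_0$ the
area of $\{\varrho<\eta\}$ is at most $CL\eta\log(1/\eta)$. On $\Omega$,
\begin{equation}\label{dbounds}
  \tau\le C(L+\log(1/\varrho)),\qquad|\nabla\tau|+|d'|\le C/\varrho,\qquad
  |d''|\le C/\varrho^2 .
\end{equation}
Moreover, for all $s\in\R$ and $\eta\ge e^{-L/2}$,
\begin{equation}\label{sublevel}
  |\{\psi\in\T:|d'(\psi)-s|\le\eta\}|\le C\eta^c .
\end{equation}
\end{lemma}

\begin{proof}
Outside the discs, a level set with value not in $\Sigma$ is a compact curve
with one boundary point at each end of the strip. It consists of one crossing
streamline and some closed ones. Both kinds persist when the starting point is
perturbed, which gives the first statement.

Away from the saddles, travel times have derivatives bounded independently of
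$L$, since $V=(1,1)+O(e^{-|X|})$. Near a saddle with value $\psi_c$ the function
$\psi$ is harmonic. There are analytic coordinates in which $\psi-\psi_c$ is a
constant multiple of $\xi_1\xi_2$ and
$V=g^{-1}(\xi_1\partial_1-\xi_2\partial_2)$, with $g>0$. In the first quadrant,
for instance, the time elapsed since $\xi_2=1$ is
$\int_{\xi_2}^1g(\xi_1\xi_2/s,s)\,ds/s$. This is $O(\log(1/\varrho))$, and its
gradient is $O(1/\varrho)$. Expanding $g$ in a power series shows that a
complete passage takes the time
\begin{equation}\label{passage}
  A_1(\psi)\log\frac1{|\psi-\psi_c|}+A_2(\psi),\qquad
  A_1,A_2\ \text{analytic},\quad A_1(\psi_c)>0 .
\end{equation}
A streamline makes a bounded number of passages. This proves \eqref{dbounds},
and the same coordinates give the bound on the area.

For \eqref{sublevel}, consider first the flow without cutoff and the limit
$d_\infty$ of $d$ as $L\to\infty$. It is analytic except at those values whose
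incoming streamline runs into a saddle. There is such a value, since otherwise
the crossing streamlines would fill the cylinder. On both sides of such a value
$d_\infty''\to+\infty$, by \eqref{passage}. Therefore $d_\infty''$ has finitely
many zeros, each of finite order, and $d_\infty$ satisfies \eqref{sublevel} for
all $\eta>0$. Finally $d-d_\infty=O(e^{-L})$ in $C^2$.
\end{proof}

\subsection{Grids and their inviscid action}

Put $a=t+y$ and $b=t-y$. Let $k$ be a large power of $3$ and let $L=\log^2k$. A
\emph{row} of wavenumber $k$ is the field
\begin{equation}\label{rowdef}
  v=V\bigl(k(x-\bar x),k(a-\vartheta)\bigr)-(0,1)
  \quad\text{in the slab }|x-\bar x|\le L/k .
\end{equation}
It equals $(1,0)$ within $1/k$ of the faces of the slab. In the coordinates
$(x,a)$ particles move with the steady velocity $V$. By Galilean invariance, $v$
solves the Euler equations with a force of $C^m_{t,x,y}$ norm at most
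\begin{equation}\label{rowforce}
  C_mk^{m+1}e^{-\log^2k},
\end{equation}
which is bounded independently of $k$. A \emph{gap} is a slab in which
$v=(1,0)$.

A \emph{grid} of type $a$ consists of $M$ successive rows of wavenumber $k$,
each of which may be followed by a gap. Their offsets $\vartheta$ are chosen so
that the functions $\psi$ of the rows continue one another, with
$\psi=k(a-x)+\mathrm{const}$ in the gaps. Thus $\psi$, $\varrho$ and $\Omega$
make sense on the whole grid. One offset in $\T$ remains free, and we call it
the \emph{phase}. A grid of type $b$ is the mirror image of one of type $a$
under $y\mapsto-y$. We write formulas for type $a$ only. A grid occupies a slab
$x_0\le x\le x_1$, of length $\ell\le1$.

A \emph{signal} is a bounded function $h(a,b)$ on $\T^2$, regarded as a function
of $(t,y)$ on a plane $x=\mathrm{const}$. Its normalized $L^2$ norm is $\|h\|$.
For $K=(\alpha,\beta)\in\Z^2$ we put $e_K=e^{i(\alpha a+\beta b)}$ and
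$|K|=\max(|\alpha|,|\beta|)$. An integral over a slab means the integral in $x$
of the average in $(t,y)$.

Let $\theta^0[h]$ be the solution of \eqref{AD} with $\nu=0$ on $\Omega$ which
equals $h$ at $x_0$. Let $T^0h$ be its trace at $x_1$. Along a streamline $a$
changes by a constant between the two faces, and $b=2t-a$. So, up to a
translation of $(a,b)$,
\begin{equation}\label{shear}
  T^0h(a,b)=h\bigl(a,\,b-2Mk^{-1}d(\psi(a))\bigr),\qquad
  \psi(a)=ka+\mathrm{const}.
\end{equation}
The grid conserves $\beta$, which we call its \emph{driving} component. It
changes $\alpha$ by multiples of $k$. For a mode $K$ we write
\[
  H=M(|K|+k).
\]

\begin{lemma}\label{lem:inviscid}
Let $\pi(K')$ be the energy of $T^0e_K$ in the mode $K'=(\alpha',\beta)$. Then
\begin{equation}\label{moment}
  \sum_{K'}|K'|^q\pi(K')\le CH^q .
\end{equation}
If $e^{-L}\le\eta\le1$ and $M|\beta|\ge k\eta^{-4}$, then
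\begin{equation}\label{spread}
  \sum_{|\alpha'|\le\eta M|\beta|}\pi(K')\le C\eta^c .
\end{equation}
\end{lemma}

\begin{proof}
We must study the Fourier coefficients of
$\Phi(a)=\exp i(\alpha a-2M\beta k^{-1}d(\psi(a)))$. We have $|\Phi|=1$ and
$|\Phi'|\le CH/\varrho$. Splitting at $\varrho=2H|s|$ gives
$\|\Phi(\cdot+s)-\Phi\|^2\le CH|s|$. So the energy in $|\alpha'|>\lambda$ is at
most $CH/\lambda$, which gives \eqref{moment}.

For \eqref{spread} we may take $\eta$ small. Average $\Phi$ over $[a,a+l]$, with
$l=1/(\eta M|\beta|)\le\eta^3/k$. This operation is a Fourier multiplier of
modulus at least $1/2$ on the modes in question. Where
$\varrho\ge\eta^{1/2}$, the argument of $\Phi$ differs on $[a,a+l]$ from its
linearization by at most $CM|\beta|k\eta^{-1}l^2\le C\eta$. If also
$|d'-\alpha/(2M\beta)|\ge\eta^{1/2}$, its slope is at least $\eta^{-1/2}/l$, and
the average is $O(\eta^{1/2})$. By \eqref{sublevel} the remaining points have
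measure at most $C\eta^c$.
\end{proof}

\subsection{The analogous estimates with viscosity}

From now on $\nu$ is small and every row has $k\le\nu^{-1/2+\delta/2}$. An
\emph{element} is a grid or a gap, in a slab $[x_0,x_1]$ of length at most one.
Continue its velocity by $(1,0)$ for $x>x_1$. Let $\theta[h]$ be the bounded
solution of \eqref{AD} in $x>x_0$, periodic in $(a,b)$, which equals $h$ at
$x_0$. Let $Th$ be its trace at $x_1$. The backward diffusion associated with
\eqref{AD} reaches $x_0$ almost surely. Hence $\theta[h]$ exists, is unique, and
satisfies $|\theta[h]|\le\sup|h|$. By uniqueness, for a grid, $T$ conserves
$\beta$ and changes $\alpha$ by multiples of $k$.

For a gap, $\theta[e_K]=e_Ke^{\lambda(x-x_0)}$, where
$\nu\lambda^2-\lambda=i(\alpha+\beta)+\nu(\alpha-\beta)^2$ and
$\lambda=-\lambda_1+i\lambda_2$ with $\lambda_1\ge0$. We call these solutions,
and their sums, \emph{free}. The real and imaginary parts of the equation read
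\[
  \lambda_1+\nu\lambda_1^2=\nu\bigl(\lambda_2^2+(\alpha-\beta)^2\bigr),\qquad
  \lambda_2(1+2\nu\lambda_1)=-(\alpha+\beta),
\]
and they give
\begin{equation}\label{lambda}
  |\lambda|\le C|K|,\qquad\nu|\lambda|^2\le\lambda_1+2\nu\lambda_1^2,\qquad
  \lambda_1\ge c\min(\nu|K|^2,\nu^{-1}).
\end{equation}

The next lemma says that diffusion against the stream can be ignored.

\begin{lemma}\label{lem:local}
If finitely many rows are added in $x\ge x_1$, the bounded solution with datum
$h$ changes on $[x_0,x_1]$ by $O(\nu^\infty)\sup|h|$, in each $C^m$.
\end{lemma}

\begin{proof}
The velocity is still $(1,0)$ on $[x_1,x_2]$, where $x_2=x_1+2\nu^{1/2}$. On
$[x_0,x_2]$ the change is at most $2P\sup|h|$, where $P$ solves \eqref{AD} with
$P=0$ at $x_0$ and $P=1$ at $x_2$. Let $\zeta(x)$ rise from $0$ to $1$ on
$[x_1,x_1+\nu^{1/2}]$. Then $P-\zeta e^{(x-x_2)/\nu}$ has zero boundary values
and solves \eqref{AD} with a source $O(\nu^\infty)$. By the energy identity and
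the Poincar\'e inequality, $P$ is $O(\nu^\infty)$ in $L^2$ on
$[x_0,x_1+\nu^{1/2}]$. So is the change, which vanishes at $x_0$. Parabolic
regularity gives the bounds in $C^m$, with the loss of a power of $\nu$.
\end{proof}

Consequently, through a succession of at most $1/\nu$ elements, the solution of
\eqref{AD} is obtained up to a uniform error $O(\nu^\infty)$ by passing the
signal through the elements one at a time.

To measure regularity at scale $r$ on a family $U$ of slabs $I$ we use the
quadratic form
\[
  \cK_U(F,r)=\sum_{I\in U}\ \inf_{F_1}\int_I
  \bigl(|F-F_1|^2+r^2|\nabla F_1|^2\bigr).
\]
It increases with $r$ and is at most $\int_U|F|^2$. Write
$D_zF=F(\cdot+z)-F$ for a spatial increment. Treating separately the points
within $r$ of a face, we have for $|z|\le r$
\begin{equation}\label{incr}
  \int_U|D_zF|^2\le C\cK_U(F,r)+C\sup|F|^2\sum_{I\in U}\min(|I|,r).
\end{equation}

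\begin{proposition}\label{prop:viscous}
Consider a grid whose rows form the family $U$, of total length $|U|$. Put
$\theta=\theta[e_K]$, $\theta^0=\theta^0[e_K]$ and $\mu=H\sqrt{\nu\ell}$. Then
\begin{gather}
  \|Te_K-T^0e_K\|^2+\frac1\ell\int_\Omega|\theta-\theta^0|^2\le C\mu^q,
  \label{compare}\\
  \cK_U(\theta,r)\le C|U|\min(1,Hr)^q+C\ell\min(1,\mu)^q .\label{regular}
\end{gather}
Moreover the energy of $Te_K$ outside the mode $K$ is at most $C\ell|K|$.
\end{proposition}

\begin{proof}
Since $|\theta|\le1$, in proving \eqref{compare} and \eqref{regular} we may
assume that $\mu\le\varrho_0/4$. On both faces
\begin{equation}\label{faces}
  \nu\|\partial_x\theta\|\le C\nu|K|+C\sqrt{\nu k}\le C\mu .
\end{equation}
Indeed $\theta$ is free near $x_0$ up to $O(\nu^\infty)$, by Lemma
\ref{lem:local}. It is exactly free for $x\ge x_1-1/k$, and \eqref{lambda} gives
$\nu|\lambda|e^{-\lambda_1/k}\le C\sqrt{\nu k}$ for every mode.

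Let $\chi_0$ be a smooth step, zero on $[0,1]$ and one on $[2,\infty)$. Put
$\chi=\chi_0(\varrho/\mu)1_\Omega$. This function is smooth and is constant
along particle paths. Let $\sigma$ be the time remaining before a particle
reaches $x_1$. By \eqref{dbounds}, and since $k\ell\ge M$,
\[
  |\nabla\chi|+|\nabla\theta^0|+\ell^{-1}|\nabla\sigma|\le CH/\varrho,\qquad
  \sigma\le C\ell\log(1/\varrho).
\]
The bound on the area in Lemma \ref{lem:stream} then gives
\begin{equation}\label{test}
  \nu\int|\nabla(\chi\theta^0)|^2
  +\frac\nu{\ell^2}\int|\nabla(\chi\sigma\theta^0)|^2
  \le C\nu\ell H^2\mu^{q-2}=C\mu^q .
\end{equation}

On $\Omega$ put $w=1-\theta\overline{\theta^0}$. It vanishes at $x_0$ and
satisfies
\begin{equation}\label{weq}
  (\partial_t+v\cdot\nabla)w=-\nu\overline{\theta^0}\Delta\theta,\qquad
  2\re w=|\theta-\theta^0|^2+(1-|\theta|^2).
\end{equation}
Let $W$ be the average of $\re w$ at $x_1$. The energy identity for $\theta$ and
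\eqref{faces} give $\nu\int|\nabla\theta|^2\le W+C\mu$. Integrate the first
equation of \eqref{weq} against $\chi$. Using \eqref{faces} and \eqref{test},
\[
  W\le C\mu+C\mu^{q/2}(W+\mu)^{1/2},
\]
and so $W\le C\mu^q$. Now integrate it against $\chi\sigma$. Since $\sigma$
decreases at unit rate along particle paths and vanishes at $x_1$, the left side
is $\int\chi w$. The right side is $O(\ell\mu^q)$. The part of $\Omega$ where
$\chi\ne1$ has measure $O(\ell\mu^q)$ as well. This proves \eqref{compare}.

For \eqref{regular} we may assume that $\eta=Hr\le\varrho_0/4$. Put
$\chi_1=\chi_0(\varrho/\eta)1_\Omega$ and
$\chi_2=\chi_0(\varrho/\eta)-\chi_1$. The function $\chi_2$ is constant along
particle paths and is supported in the fluid trapped by the rows. Testing
\eqref{AD} with $\chi_2^2\overline\theta$ gives
\[
  \int\chi_2^2|\nabla\theta|^2\le4\int|\nabla\chi_2|^2\le C|U|k^2\eta^{q-2}.
\]
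Hence $F_1=\chi_1\theta^0+\chi_2\theta$ satisfies
$r^2\int_U|\nabla F_1|^2\le C|U|\eta^q$. By \eqref{compare} it also satisfies
$\int_U|\theta-F_1|^2\le C|U|\eta^q+C\ell\mu^q$.

For the last statement subtract from $\theta$ the free solution with datum
$e_K$. The difference is bounded by $2$ and vanishes at $x_0$. It solves
\eqref{AD} with a source $O(|K|)$ supported in the grid. In its energy identity
the viscous boundary term at $x_1$ has a favorable sign, because
$\lambda_1\ge0$. So its squared norm at $x_1$ is at most $C\ell|K|$.
\end{proof}

Estimates for single modes suffice if the phase is chosen at random, uniformly
in $\T$. Let $\mathcal A$ be one of the linear maps $T$, $T^0$, $\theta[\cdot]$,
$\theta^0[\cdot]$, or the difference of a viscous map and its inviscid
counterpart. Let $\mathcal Q$ be a nonnegative quadratic form, bounded on $L^2$
and invariant under translations of $(a,b)$. Then
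\begin{equation}\label{average}
  \Ex\,\mathcal Q(\mathcal Ah)=\sum_K|\hat h_K|^2\,\mathcal Q(\mathcal Ae_K),
\end{equation}
and the right side does not depend on the phase. Indeed the grid is invariant
under translations of $b$, so averaging over its phase amounts to averaging over
all translates of $h$. This removes the cross terms.

\section{Estimates of energy spectra}\label{sec3}

For a time periodic field $u$ on $\T^3$ let $\langle\cdot\rangle$ be the average
over space and time, and let $\eps^\nu=\nu\langle|\nabla u|^2\rangle$. On the
torus the spectrum is a sum of point masses, so we use its integral
\[
  \cE(\kappa)=\int_\kappa^\infty E
  :=\Bigl\langle\sum_{|\xi|>\kappa}|\hat u(\xi,t)|^2\Bigr\rangle,\qquad
  u=\sum_{\xi\in\Z^3}\hat u(\xi,t)e^{i\xi\cdot x}.
\]
The structure functions $S_2(r)$ and $S_3(r)$ are the averages over the sphere
$|z|=r$ of $\langle|D_zu|^2\rangle$ and of $\langle(D_zu\cdot z/r)^3\rangle$.
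In particular
\begin{equation}\label{S2E}
  S_2(r)=2\int_0^\infty\Bigl(1-\frac{\sin\kappa r}{\kappa r}\Bigr)
  E(\kappa)\,d\kappa .
\end{equation}
The ideal spectrum \eqref{K41} gives $S_2=c_2C_0(\eps r)^{2/3}$, with
$c_2=2\int_0^\infty(1-s^{-1}\sin s)s^{-5/3}ds$.

\subsection{Kolmogorov spectrum}

Consider solutions $u^\nu$ along a sequence $\nu\to0$. We say that they
\emph{obey Kolmogorov's laws up to} $\kappa_*(\nu)$, with constant $C_0$, if
$\eps^\nu\to\eps>0$ and each of the ratios
\begin{equation}\label{ratios}
  \frac{\cE(\kappa)}{\frac32C_0\eps^{2/3}\kappa^{-2/3}},\qquad
  \frac{S_2(1/\kappa)}{c_2C_0(\eps/\kappa)^{2/3}},\qquad
  \frac{S_3(1/\kappa)}{-\frac45\eps/\kappa}
\end{equation}
satisfies
\[
  \lim_{\kappa_1\to\infty}\ \limsup_{\nu\to0}\
  \sup_{\kappa_1\le\kappa\le\kappa_*(\nu)}|\,\text{ratio}-1\,|=0 .
\]
By taking differences, \eqref{K41} then holds on average over the shells
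$[\kappa,(1+\eta)\kappa]$ in this range, for each fixed $\eta>0$. Since
$\eps^\nu\ge\nu\kappa^2\cE(\kappa)$, one must have
$\kappa_*(\nu)=O(\nu^{-3/4})$.

\begin{theorem}\label{thm:full}
Let $C_0>0$, let $m\ge0$ be an integer, and let $0<\gamma<3/(2m+4)$. Every
sequence of viscosities tending to zero has a subsequence along which
\eqref{NS} has smooth, uniformly bounded solutions $u^\nu$, of mean zero and of
period $2\pi$ in time, with the following properties.
\begin{enumerate}
\item Their forces $f^\nu$ are divergence free and converge in
$C^m(\T\times\T^3)$ to a $C^\infty$ force $f$.
\item They obey Kolmogorov's laws up to $\nu^{-\gamma}$, with constant $C_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:smooth}
The same holds with $f^\nu\to f$ in $C^\infty$, if $\nu^{-\gamma}$ is replaced
by any function $\kappa_*(\nu)=\nu^{-o(1)}$ tending to infinity. In both
theorems $u^\nu$ converges strongly in $L^2(\T\times\T^3)$ to a bounded weak
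solution $u$ of the Euler equations with force $f$. It satisfies
$\langle f\cdot u\rangle=\eps>0$, and its three ratios \eqref{ratios} tend to
one as $\kappa\to\infty$.
\end{theorem}

Both theorems follow from a statement at each small viscosity. Here and below,
constants may also depend on $C_0$.

\begin{theorem}\label{thm:quant}
Let $\nu$ be small, and suppose that
\begin{equation}\label{kappa2}
  \exp\sqrt{\log(1/\nu)}\le\kappa_2\le\nu^{-3/4+3\delta}.
\end{equation}
There is a smooth solution of \eqref{NS}, of mean zero and of period $2\pi$ in
time, with divergence free force $f_1+f_2$, such that for every $m$
\[
  |u|\le C,\qquad C^{-1}\le\eps^\nu\le C,\qquad\|f_1\|_{C^m}\le C_m,\qquad
  \|f_2\|_{C^m}\le C_m\nu\kappa_2^{(2/3+2\delta)(m+2)} .
\]
Furthermore
\begin{equation}\label{twothirds}
  S_2(r)=(1+o(1))\,c_2C_0(\eps^\nu r)^{2/3}\qquad\text{for }r\ge1/\kappa_2,
\end{equation}
where $o(1)\to0$ as $r\to0$, uniformly in $\nu$ and $\kappa_2$.
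\end{theorem}

The construction uses the wavenumbers
\[
  k_s=3^{s^4},\qquad s\ge1 .
\]
For fixed $s'>0$ the ratio $k_{n+s'}/k_n$ lies between $e^{cn^3}$ and
$e^{Cn^3}$. It therefore dominates $e^{Cn^2}$, and yet it is $k_n^{o(1)}$. In an
exponent of $k_n$, the symbol $o(1)$ refers to $n\to\infty$ and is uniform in
$\nu$ and $\kappa_2$. We fix a large integer $n_1$, then a larger one $n_0$, and
then take $\nu$ small. Every row will have wavenumber at most
\begin{equation}\label{kmax}
  \kappa_2^{2/3+2\delta}\le\nu^{-1/2+\delta/2}.
\end{equation}

Put $q_1=\frac23+\frac\delta2$ and $q_2=\frac23+\frac\delta4$. By \eqref{kmax},
\begin{equation}\label{nusmall}
  \nu^{q/2}\le r^{q_1}\qquad\text{for }r\ge1/\kappa_2 .
\end{equation}
Let $[F]_U$ be the sum of $r^{-q_2}\cK_U(F,r)$ over the scales
$r=2^i/\kappa_2\le2$, $i\ge0$. Then $\cK_U(F,r)\le2[F]_Ur^{q_2}$ for
$1/\kappa_2\le r\le1$. If $F$ is random and $\Ex\cK_U(F,r)\le Ar^{q_1}$ at these
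scales, then $\Ex[F]_U\le CA$.

\subsection{The inertial range}

Choose $\varphi\ge0$ in $C_c^\infty(-\frac23,\frac23)$ with
$\sum_n\varphi(s-n)=1$. Define $\varphi_n(k_s)=\varphi(s-n)$, and
$\varphi_n=0$ on $(0,3)$. As a function of $\log\kappa$, $\varphi_n(\kappa)$ has
Lipschitz constant $O(n^{-3})$. Let $n_*$ be the least integer with
$k_{n_*}\ge\kappa_2$. Then
\begin{equation}\label{partition}
  \sum_{n_0\le n\le n_*}\varphi_n(\kappa)=1\qquad
  \text{for }k_{n_0}\le\kappa\le\kappa_2 .
\end{equation}

\emph{Stage} $n$ is a grid of $M=k_{n+1}/k_{n-1}$ rows. Its wavenumber $k$ is
the least power of $3$ above $k_n^{2/3+\delta}$. Its $j$th row is followed by a
gap of length
\begin{equation}\label{gaps}
  \ell_j=\Lambda^{-1}j^{-5/3}\varphi_n(jk_{n-1}),\qquad
  \Lambda\in\{e^{i/n}k_{n-1}^{2/3}:i\in\Z,\ |i|\le2n^3\}.
\end{equation}
The signal will enter at wavenumbers near $k_{n-1}$, and will have wavenumbers
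near $jk_{n-1}$ in the $j$th gap. For every choice of $\Lambda$,
\begin{equation}\label{lengths}
  \sum_j\ell_j\le Ce^{2n^2}k_{n-2/3}^{-2/3},\qquad
  |U|=k_n^{-2/3-\delta+o(1)},\qquad\ell\le k_n^{-2/3+o(1)} .
\end{equation}

A \emph{cascade} consists of the stages $n_0\le n\le n_*$ of one parity, in
increasing order and of alternating types, beginning with type $a$. There are
two cascades. Each has length at most $1/10$, and all their wavenumbers are
multiples of $k_{n_1}$. A cascade whose first stage is $n$ receives the signal
\begin{equation}\label{input}
  e^{i\beta_0b},\qquad\beta_0=k_{n-1}+\tfrac12(k_{n_1}-1).
\end{equation}
In a gap, an inviscid solution is a function of $(a-x,b-x)$. A shift by
$z=(z_1,z_2)$ changes these arguments by $z_2-z_1$ and $-z_2-z_1$. Let $z^{(n)}$
be the first of these numbers if stage $n$ has type $a$, and the second if it
has type $b$.

\begin{proposition}\label{prop:cascade}
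The phases and the numbers $\Lambda$ can be chosen so that the following holds.
Let $\theta$ be obtained by passing \eqref{input} through the stages of a
cascade, and be continued outside it by any function bounded by $C$. For
$|z|\le r$ and $r\ge1/\kappa_2$,
\[
  \int_{\rm cascade}|D_z\theta|^2
  =c_*\sum_n\varphi_n(1/r)|z^{(n)}|^{2/3}+o(r^{2/3}),\qquad
  c_*=\int_0^\infty\frac{|e^{is}-1|^2}{s^{5/3}}\,ds ,
\]
uniformly as $r\to0$. The sum is over the stages of the cascade.
\end{proposition}

\begin{proof}
\emph{Choice of the parameters.} Let $h$ and $h^0$ be the viscous and the
inviscid signals entering stage $n$. We take the stage to have type $a$. Note
that $|h^0|=1$. We maintain the bounds
\begin{align}
  \sum_K|K|^q|\hat h^0_K|^2&\le e^{n^2}k_{n-1}^q,\label{I1}\\
  \sum_{|\beta|<e^{-n^2}k_{n-1}}|\hat h^0_K|^2&\le\frac14-\frac1n,\label{I2}\\
  \|h-h^0\|^2&\le\nu^{q/2}k_n^{2/3-\delta/3}.\label{I3}
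\end{align}
They hold at the first stage. Write $h^0=\sum_\beta h^0_\beta(a)e^{i\beta b}$.
On the pairs $(\beta,a)\in\Z\times\T$ define a probability measure and a
function by
\[
  d\fm=|h^0_\beta(a)|^2\frac{da}{2\pi},\qquad Z=2\beta d'(\psi(a)).
\]
Let $h^0_j$ be the inviscid signal after $j$ rows, so that $h^0_M=T^0h^0$ up to
a translation. Put $m_j=\sum_K|K|^q|\widehat{h^0_j}(K)|^2$.

Fix $\Lambda$ and take the phase at random. By \eqref{average}, \eqref{moment},
\eqref{dbounds} and \eqref{I1},
\begin{equation}\label{E1}
  \Ex m_j\le Ce^{n^2}(jk_{n-1})^q,\quad
  \Ex\sum_j\ell_jm_j\le Ce^{3n^2}k_{n+2/3}^{q-2/3},\quad
  \Ex\int|Z|^qd\fm\le Ce^{n^2}k_{n-1}^q .
\end{equation}
By \eqref{spread} with $\eta=e^{-n}$,
\begin{equation}\label{E2}
  \Ex\sum\bigl\{|\widehat{T^0h^0}(K)|^2:\ |\beta|\ge e^{-n^2}k_{n-1},\
  |\alpha|<e^{-(n+2)^2}k_{n+1}\bigr\}\le Ce^{-cn}.
\end{equation}
Next split $h=(h-h^0)+h^0$. For the first part use \eqref{average},
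$|\theta[e_K]|\le1$ and \eqref{I3}. For the second use \eqref{average} and
Proposition \ref{prop:viscous}, noting that
\[
  \sum_K|\hat h^0_K|^2\mu^q\le\nu^{q/2}k_n^{2q/3+o(1)},\qquad
  |U|\sum_K|\hat h^0_K|^2(Hr)^{q_1}\le k_n^{-\delta/2+o(1)}r^{q_1}.
\]
With \eqref{nusmall} and \eqref{lengths} this gives
\begin{equation}\label{E3}
\begin{gathered}
  \Ex\|Th-T^0h^0\|^2\le3\nu^{q/2}k_n^{2/3-\delta/3},\\
  \Ex\int_{\rm gaps}|\theta[h]-\theta^0[h^0]|^2\le\nu^{q/2}k_n^{-\delta/4},
  \qquad\Ex\bigl[\theta[h]\bigr]_U\le k_n^{-\delta/4}.
\end{gathered}
\end{equation}

Taking $j=M$ in the first bound of \eqref{E1}, and letting $\Lambda$ run over
its possible values, we have $O(n^3)$ nonnegative random variables in
\eqref{E1}--\eqref{E3}. Choose a phase for which each is at most $n^4$ times its
mean. Then \eqref{I1}--\eqref{I3} hold at stage $n+2$, whichever $\Lambda$ is
used.

It remains to choose $\Lambda$. The $a$-marginal of $\fm$ is uniform. So by
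\eqref{I2} and \eqref{sublevel}, $|Z|\ge e^{-n^2-n}k_{n-1}$ on a set of measure
at least $1/2$. Together with our choice of phase, this gives
\begin{equation}\label{Zbounds}
  \int|Z|^qd\fm\le e^{2n^2}k_{n-1}^q,\qquad
  e^{-n^2}k_{n-1}^{2/3}\le\Lambda_*:=\int|Z|^{2/3}d\fm\le e^{2n^2}k_{n-1}^{2/3}.
\end{equation}
We take $\Lambda$ with $|\log(\Lambda/\Lambda_*)|\le1/n$.

\emph{Reduction to the inviscid signal.} Stage $n$ has $k_n^{o(1)}$ rows and
gaps $I$, each of length at most $k_n^{-1/2}$. So over the whole cascade
\begin{equation}\label{facesum}
  \sum_I\min(|I|,r)\le r^q\sum_I|I|^\delta\le Cr^q .
\end{equation}
By \eqref{incr} and our choice of phases, the rows contribute $O(r^{q_2})$ to
$\int|D_z\theta|^2$. On the gaps, the squared $L^2$ distance from $\theta$ to
the inviscid solution is $O(\nu^{q/2})=O(r^{q_1})$. It is therefore enough to
prove the asymptotic formula for $\sum_nG_n$, where
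\[
  G_n=\sum_j\ell_j\|Dh^0_j\|^2
\]
and $D$ is the increment of a signal under the shift $(z_2-z_1,-z_2-z_1)$.
Define $s$ by $k_s=1/r$.

\emph{The distant stages.} If $n\ge s+1$, then \eqref{lengths} gives
$G_n\le4\sum\ell_j\le e^{-cn^3}r^{2/3}$. If $n\le s-1$, then
\[
  G_n\le Cr^q\sum_j\ell_jm_j\le e^{4n^2}(k_{n+2/3}/k_s)^{q-2/3}r^{2/3}
  \le e^{-cs^3}r^{2/3}.
\]
The sum over these stages is $o(r^{2/3})$.

\emph{The stage with $|n-s|<1$.} Here $r=k_n^{-1+o(1)}$. Put
\[
  \Gamma(a)=2k^{-1}\bigl(d(\psi(a+z^{(n)}))-d(\psi(a))\bigr).
\]
By \eqref{shear} and a change of the variable $b$, the norm $\|Dh^0_j\|$ differs
by at most $\|Dh^0\|$ from
\[
  \|h^0(a,b-j\Gamma(a))-h^0(a,b)\|
  =\Bigl(\int|e^{ij\beta\Gamma}-1|^2d\fm\Bigr)^{1/2}.
\]
This error is negligible, since by \eqref{I1} and \eqref{lengths}
\[
  \sum_j\ell_j\|Dh^0\|^2\le Ce^{3n^2}(k_{n-1}/k_{n-2/3})^{2/3}r^{2/3}
  =o(r^{2/3}).
\]
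Outside a set of $\fm$-measure $k_n^{-1/30}$ we have $|\beta|\le k_n^{21/20}$
and $\varrho\ge k_n^{-1/20}\gg kr$. There \eqref{dbounds} gives
\[
  j|\beta\Gamma-Zz^{(n)}|\le CM|\beta|kr^2\varrho^{-2}\le k_n^{-1/10}.
\]
Since $\sum\ell_j\le k_n^{o(1)}r^{2/3}$, we may replace $\beta\Gamma$ by
$Zz^{(n)}$. Thus it remains to evaluate
\begin{equation}\label{Qint}
  \frac1\Lambda\int Q(Zz^{(n)})\,d\fm,\qquad
  Q(w)=\sum_{j\ge1}\varphi_n(jk_{n-1})\frac{|e^{ijw}-1|^2}{j^{5/3}} .
\end{equation}

We claim that, uniformly in $w\ne0$ as $n\to\infty$,
\begin{equation}\label{Qasym}
  Q(w)=|w|^{2/3}\bigl(c_*\varphi_n(k_{n-1}/|w|)+o(1)\bigr).
\end{equation}
If $|w|\le e^{-n}$, replace $\varphi_n(jk_{n-1})$ by $\varphi_n(k_{n-1}/|w|)$.
The difference is at most $Cn^{-3}|\log(j|w|)|$, which contributes
$O(n^{-3}|w|^{2/3})$. The sum that remains is $|w|^{2/3}$ times a Riemann sum
for $c_*$ with step $|w|$. If $|w|>e^{-n}$, then $\varphi_n(k_{n-1}/|w|)=0$ and
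$Q(w)\le e^{-cn^3}$. This proves \eqref{Qasym}.

By \eqref{Zbounds}, the probability measure $\Lambda_*^{-1}|Z|^{2/3}\fm$ gives
mass $1-o(1)$ to the set where $|\log(|Z|/k_{n-1})|\le n^{5/2}$. On that set
\[
  \varphi_n(k_{n-1}/|Zz^{(n)}|)=\varphi_n(1/|z^{(n)}|)+O(n^{-1/2}).
\]
Hence \eqref{Qint} equals
$|z^{(n)}|^{2/3}(c_*\varphi_n(1/|z^{(n)}|)+o(1))$. As $|z^{(n)}|\le2r$,
replacing $\varphi_n(1/|z^{(n)}|)$ by $\varphi_n(1/r)$ costs
$O(n^{-3}r^{2/3})$.
\end{proof}

\subsection{Dissipation of the energy}

The signal that leaves a cascade still has some energy at every wavenumber. If
it travelled a distance of order one, it would destroy the law just obtained. We
remove it with a filter which is much thinner than the cascade at each scale.

Let $N$ be the least integer with $k_N\ge\kappa_2^{2/3+\delta}$, and put
$J=\lceil\log_2(1/\nu)\rceil+1$. By \eqref{kappa2},
\begin{equation}\label{NJ}
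  cN^4\le J\le CN^8,\qquad k_N^{-1+o(1)}\le\kappa_2^{-q_1}.
\end{equation}
For $n_1\le n\le N$ put $M_n=(k_n/k_{n-1})^2$. We use the following parts.
\begin{itemize}
\item A \emph{step} of level $n$ is a gap of length $M_n^4/k_n$, followed by a
grid of $M_n$ adjacent rows of wavenumber $k_n$.
\item A \emph{round} consists of $J$ steps of level $N$, of alternating types.
The first type is chosen by a fair coin.
\item The block $B_N$ consists of $J^2$ rounds.
\item For $n<N$ the block $B_n$ consists of $n^5+1$ blocks $B_{n+1}$, separated
by $n^5$ steps of level $n$. The type of each of these steps is chosen by a fair
coin.
\end{itemize}
All coins and phases are independent. The \emph{filter} is $B_{n_1}$. It
contains $k_n^{o(1)}$ steps of level $n$, each of length $k_n^{-1+o(1)}$, so its
length is at most $1/10$.

By \eqref{average}, the mean energies $\Ex|\hat h_K|^2$ of the signal evolve
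from step to step like the law of a Markov chain on $\Z^2$. The probability of a
transition from $K$ to $K'$ is the energy in the mode $K'$ of the response to
$e_K$. These probabilities have sum at most one, and with the remaining
probability we say that the chain is \emph{killed}. Events concerning the state
of the chain are understood to include its survival.

Let $[K]_n$ be the representative of $K$ modulo $k_n\Z^2$ with
$|[K]_n|<k_n/2$. Each of its components is no larger in modulus than that of
$K$. It is conserved by all steps of level $n$ or more.

\begin{lemma}\label{lem:step}
Let the chain enter a step of level $n$ and type $a$ in the state
$K=(\alpha,\beta)$.
\begin{enumerate}
\item If $|\beta|>k_{n-1}/2$, then except with probability $M_n^{-c}$ it is
either killed or leaves with $|\alpha'|>\max(2|\beta|,k_n)$.
\item If $|K|\ge1/\nu$, it is killed except with probability $M_n^{-c}$.
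\item It moves to a different state with probability at most
$|K|k_n^{-1+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=M_n$ and $k=k_n$. Suppose first that $\nu|K|^2M^4/k\ge M^{1/2}$, as is
the case in (2). By \eqref{lambda} the chain survives the gap with probability
at most $\exp(-cM^{1/2})$. Otherwise, for the grid,
\[
  \mu^2\le CM^3L\,\nu(|K|^2+k^2)/k\le CLM^{-1/2}+CM^3L/k\le M^{-1/3}.
\]
Then (1) follows from \eqref{compare} and from \eqref{spread} with
$\eta=M^{-1/10}$, because $M|\beta|\ge kM^{1/2}/2$. Statement (3) is the last
part of Proposition \ref{prop:viscous}.
\end{proof}

\begin{lemma}\label{lem:block}
Let $n_1\le n\le N$, and let the chain enter $B_n$ in the state $K$.
\begin{enumerate}
\item If $|[K]_n|>k_{n-1}/2$, it survives with probability at most
$(15/16)^{n^5}$.
\item If $|K|>k_{n-1}/2$, it survives with probability at most $3/4$.
\item For every $K$, the final state $K'$ satisfies, for every $m>0$,
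\[
  \Ex|[K']_N|^m\le C_mk_{n-1}^m,\qquad
  \Pb(K'\ne[K']_N)\le k_{n-1}k_N^{-1+o(1)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a round begins in a state with $|K|>k_{N-1}/2$. With probability at
least $1/2$, its first step is driven by a component of that size. Then, by
Lemma \ref{lem:step} and except with probability $JM_N^{-c}\le1/2$, the driving
component at least doubles from step to step until the chain is killed. The
killing occurs within the round, since $2^{J-1}\ge1/\nu$. Thus
\begin{equation}\label{round}
  \text{a round begun with }|K|>k_{N-1}/2
  \text{ kills with probability at least }1/4 .
\end{equation}
With \eqref{NJ} this proves (1) and (2) for $n=N$.

We continue by descending induction. In case (1), consider one step of level $n$
and the block $B_{n+1}$ after it. The class $[K]_n$ is conserved, so with
probability at least $1/2$ the step is driven by a component larger than
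$k_{n-1}/2$. Then with probability at least $1/2$ the chain is killed or leaves
the step with $|K|>k_n$. In the latter case the block kills it with probability
at least $1/4$. Each of the $n^5$ such pairs therefore kills with probability at
least $1/16$, which is (1). For (2), apply (1) if $|K|<k_n/2$. Otherwise apply
(2) to the first block $B_{n+1}$.

For (3), let $K_*$ be the value of $[\,\cdot\,]_N$ on entering the last block
$B_N$. It equals $[K']_N$ if the chain survives. For $n\le i<N$, the block $B_n$
ends with a block $B_i$. If $k_{i-1}/2<|K_*|<k_i/2$, then $[\,\cdot\,]_i=K_*$
throughout that $B_i$, and the chain has survived all but the last of its pairs.
Hence
\begin{equation}\label{tails}
  \Pb(k_{i-1}/2<|K_*|<k_i/2)\le(15/16)^{i^5-1},\qquad n\le i<N .
\end{equation}
For $|K_*|>k_{N-1}/2$ we apply (1) to the last $B_N$. Since $\log k_i=O(i^4)$,
the bound on the moments follows.

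By \eqref{round}, the probability of surviving the last $B_N$ while beginning
each round with $|K|>k_{N-1}/2$ is at most $(3/4)^{J^2}=O(\nu^\infty)$. On any
other surviving path, $|K_*|\le k_{N-1}/2$ and the chain visits $K_*$. To end
elsewhere it must leave $K_*$ at one of $J^3$ steps. Given $K_*$, this has
probability at most $J^3|K_*|k_N^{-1+o(1)}$, by Lemma \ref{lem:step}. Averaging
with the help of \eqref{tails} completes the proof.
\end{proof}

What remains after the filter must not travel around the torus and enter a
cascade again. We will cancel its low modes by a smooth force and dissipate the
others. For this purpose the filter is followed by the \emph{absorber}. It
consists of gaps $I_0,\dots,I_{J^2-1}$, each followed by a round, and of a final
gap. The gap $I_0$ and the final gap have length $1/10$, and the others have
length $J^{-3}$.

Let $h_0$ be the signal leaving the filter. Let $g_i$ be the part of $h_i$ with
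$|K|<k_N/2$. Define $h_{i+1}$ by passing $h_i-g_i$ through $I_i$ and the round
after it.

\begin{proposition}\label{prop:filter}
Let the filter receive the signal that leaves a cascade. The coins and phases of
the filter and the absorber can be chosen so that, for every $m$,
\begin{gather}
  \|h_0\|^2\le\tfrac12,\qquad\|h_{J^2}\|=O(\nu^\infty),\qquad
  \|h_0-g_0\|^2+\sum_{i\ge1}\|h_i\|^2\le C\kappa_2^{-q_1},\label{F1}\\
  \|g_0\|_{H^m}\le C_m,\qquad\sum_{i\ge1}\|g_i\|_{H^m}^2\le C_mk_N^{-1/3},
  \label{F2}
\end{gather}
and so that $[\theta]_U\le C$, where $U$ is the family of rows and gaps of the
filter.
\end{proposition}

\begin{proof}
We first bound the means. By \eqref{input}, every mode of the incoming signal
has $|[K]_{n_1}|=(k_{n_1}-1)/2$. So Lemma \ref{lem:block} gives
$\Ex\|h_0\|^2\le1/8$. It also gives $\Ex\|g_0\|_{H^m}^2\le C_m$ and
$\Ex\|h_0-g_0\|^2\le k_N^{-1+o(1)}$.

In the absorber the chain is subject to an additional killing, of the states
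with $|K|<k_N/2$ at the start of each $I_i$. Hence
$\Ex\|h_i\|^2\le(3/4)^ik_N^{-1+o(1)}$ for $i\ge1$, by \eqref{round}. The class
$[\,\cdot\,]_N$ is conserved. So if $K'$ is the state on leaving the filter, the
Cauchy--Schwarz inequality gives
\[
  \Ex\sum_{i\ge1}\|g_i\|_{H^m}^2
  \le C_m\Ex\bigl((1+|[K']_N|)^{2m};\,K'\ne[K']_N\bigr)\le C_mk_N^{-1/3}.
\]

Now consider $\cK$. The steps of level $N$ contribute at most their total
length, which is $k_N^{-1+o(1)}$. By \eqref{regular} and \eqref{lambda}, a step
of level $n<N$ that receives $e_K$ contributes at most
\[
  k_n^{-1+o(1)}\min\Bigl(1,(|K|+k_n)\bigl(r+\sqrt{\nu/k_n}\bigr)\Bigr)^q .
\]
Every such step comes directly after a block $B_{n+1}$. By \eqref{average} and
Lemma \ref{lem:block}(3), its mean contribution is at most
\[
  k_n^{-1+o(1)}\Bigl((k_nr)^q+(\nu k_n)^{q/2}+k_nk_N^{-1+o(1)}\Bigr).
\]
Summing over all steps, and using \eqref{nusmall} and \eqref{NJ},
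\[
  \Ex\cK_U(\theta,r)\le C(r^q+\nu^{q/2})+k_N^{-1+o(1)}\le Cr^{q_1},\qquad
  1/\kappa_2\le r\le2 .
\]
Thus $\Ex[\theta]_U\le C$.

List these random variables in a fixed order as $W_1=\|h_0\|^2,W_2,\dots$. With
probability at least $1/2$ we have $W_l\le2^{l+1}\Ex W_l$ for all $l$. Any such
outcome has the stated properties.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
\emph{The third component.} For each of the two cascades, place in succession a
gap of length $1/10$, the cascade, a filter and an absorber. Their parameters
are those of Propositions \ref{prop:cascade} and \ref{prop:filter}. The total
length is less than one, and all wavenumbers obey \eqref{kmax}.

For this velocity field, let $\theta_{\rm in}$ be the bounded solution of
\eqref{AD} that starts at the beginning of the first gap. Its datum is the
multiple of $e^{i\beta_0b}$ which this gap transforms into \eqref{input}. Let
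$\theta_i$ be the bounded solution that starts at the beginning of $I_i$ with
datum $g_i$. Put
\[
  \Theta=\zeta(x)\Bigl(\theta_{\rm in}-\sum_{0\le i<J^2}\zeta_i(x)\theta_i\Bigr).
\]
Here $\zeta$ rises from $0$ to $1$ in the middle of the first gap and returns to
$0$ in the middle of the final gap. The function $\zeta_i$ rises from $0$ to $1$
in the middle half of $I_i$. Then $\Theta$ is smooth, and it is bounded by
\eqref{F2}. By Lemma \ref{lem:local}, it agrees up to $O(\nu^\infty)$ with the
functions studied above in the cascade and in the filter, and with $h_i$ at the
start of $I_i$.

The function $\Theta$ solves \eqref{AD} with a source supported where a cutoff
varies. There the source consists of derivatives of the cutoff multiplied by a
free solution or its $x$ derivative, up to $O(\nu^\infty)$. The data of these
free solutions are a bounded multiple of $e^{i\beta_0b}$, the $g_i$, and
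$h_{J^2}$. Derivatives of the $\zeta_i$, $i\ge1$, cost powers of $J=k_N^{o(1)}$.
So by \eqref{F1}, \eqref{F2} and \eqref{lambda}, the source is bounded in every
$C^m$.

It follows that $\nu\int|\nabla\Theta|^2\le C$. On the other hand, apply the
energy identity between the start of the cascade and the end of the filter. The
viscous boundary terms tend to zero, as in \eqref{faces}, and so
\begin{equation}\label{diss}
  2\nu\int|\nabla\Theta|^2\ge1-\|h_0\|^2-o(1)\ge\tfrac14 .
\end{equation}

Let $|z|\le r$ and $1/\kappa_2\le r\le1$. The filter contributes $O(r^{q_2})$ to
$\int|D_z\Theta|^2$, by \eqref{incr}, Proposition \ref{prop:filter} and the
argument for \eqref{facesum}. We treat the absorber as a single slab. There we
compare $\Theta$ with $1-\zeta_0$ times the free solution with datum $g_0$,
which has bounded gradient. The squared $L^2$ distance is
$O(\kappa_2^{-q_1})$, by \eqref{F1} and because the rounds have total length
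$k_N^{-1+o(1)}$. So the absorber contributes $O(r^{q_1})$. The first gap
contributes $O(r)$.

Now place the two arrangements in disjoint slabs of $\T^2$, with $v=(1,0)$
elsewhere, and let $\Theta$ denote the sum of the two functions. For $z$ on the
sphere of radius $r$ in $\R^3$, the averages of $|z_2-z_1|^{2/3}$ and of
$|z_2+z_1|^{2/3}$ are equal. Proposition \ref{prop:cascade} and
\eqref{partition} show that the spherical average of
$\frac12\langle|D_z\Theta|^2\rangle$ is
\begin{equation}\label{Thetalaw}
  (c_1+o(1))\,r^{2/3},\qquad r\ge1/\kappa_2,
\end{equation}
with an absolute constant $c_1>0$.

\emph{The planar flow.} By \eqref{rowforce}, $v$ solves the Euler equations with
a force bounded in every $C^m$. Adding $f_2=(-\nu\Delta v,0)$ makes it a
solution of the Navier--Stokes equations. By \eqref{kmax}, $f_2$ has the stated
bounds and $\nu\langle|\nabla v|^2\rangle\le C\nu^\delta$. There are $k^{o(1)}$
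rows of each wavenumber $k$, and each has length $k^{-1+o(1)}$. Hence
\begin{equation}\label{vlaw}
  \langle|D_zv|^2\rangle\le\sum_{k=3^i}k^{-1+o(1)}\min(1,kr)\le Cr^q .
\end{equation}

\emph{The solution.} Put $u=(v,A\re\Theta)$. We have $\beta_0\equiv1$ modulo
$3$, and all the wavenumbers of the rows are multiples of $3$. So a shift of $t$
or of $y$ by $2\pi/3$ multiplies $\Theta$ by a nontrivial cube root of unity. It
follows that $\Theta$ has zero mean, and that
$\langle(\re F)^2\rangle=\frac12\langle|F|^2\rangle$ when $F$ is an increment or
a derivative of $\Theta$.

By \eqref{diss}, $\eps_1=\frac\nu2\langle|\nabla\Theta|^2\rangle$ lies between
two positive constants. So does the number $A>0$ defined by
\[
  c_1A^2=c_2C_0(A^2\eps_1)^{2/3}.
\]
Then $\eps^\nu=A^2\eps_1+O(\nu^\delta)$, and \eqref{twothirds} follows from
\eqref{Thetalaw} and \eqref{vlaw}. Note that $r\to0$ forces $\nu\to0$, since
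$r\ge1/\kappa_2$.

It remains to normalize. The mean of $v_2$ is a bounded constant. We cancel it
by adding a smooth shear $v_2(x)$ in an unused slab, which requires only a
smooth force. The mean of $v_1$ is one, and we remove it by passing to the frame
that moves with velocity $(1,0,0)$. This preserves the period $2\pi$. Finally we
put the gradient part of $f_1$ into the pressure. None of these changes affects
the estimates.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:full} and \ref{thm:smooth}]
For Theorem \ref{thm:full} take $\kappa_2=\nu^{-\gamma'}$, with
$\gamma<\gamma'<3/(2m+4)$. Choose $\delta$ so small that \eqref{kappa2} holds
and $\gamma'(\frac23+2\delta)(m+2)<1$. For Theorem \ref{thm:smooth} take
$\kappa_2=\kappa_*\exp\sqrt{\log(1/\nu)}$. Then $f_2\to0$ in $C^m$ in the first
case, and in $C^\infty$ in the second. Along a subsequence, $f_1\to f$ in
$C^\infty$ and $\eps^\nu\to\eps>0$. We must show that the ratios \eqref{ratios}
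tend to one whenever $\kappa\to\infty$ and $\kappa/\kappa_2\to0$. For $S_2$ this
is \eqref{twothirds}. Since $1-s^{-1}\sin s$ is comparable to $\min(1,s^2)$,
\eqref{S2E} also gives, for all $r$ and $\kappa$,
\begin{equation}\label{upper}
  S_2(r)\le C\max(r,1/\kappa_2)^{2/3},\qquad\cE(\kappa)\le CS_2(1/\kappa).
\end{equation}

\emph{The spectrum.} Let $\mathbf g$ be a standard Gaussian vector in $\R^3$.
For $\lambda>0$,
\[
  \tfrac12\,\Ex\,S_2\bigl(\sqrt{2\lambda}\,|\mathbf g|/\kappa\bigr)
  =\int_0^\infty\bigl(1-e^{-\lambda\kappa'^2/\kappa^2}\bigr)E(\kappa')\,d\kappa'
  =\lambda\int_0^\infty e^{-\lambda s}\cE(\kappa\sqrt s)\,ds .
\]
Multiply by $\kappa^{2/3}$. By \eqref{twothirds}, \eqref{upper} and dominated
convergence, the left side tends to its value for the ideal spectrum. So the
Laplace transforms of $\kappa^{2/3}\cE(\kappa\sqrt s)$ converge to that of
$\frac32C_0\eps^{2/3}s^{-1/3}$. By the continuity theorem
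\cite[Ch.~XIII.1]{Fe}, the integrals of these functions over bounded intervals
converge. The functions are monotone and the limit is continuous, so they
converge at $s=1$.

\emph{The four-fifths law.} A smooth time periodic solution satisfies the
K\'arm\'an--Howarth--Monin identity \cite[Ch.~6]{Fr},
\[
  \nabla_z\cdot\langle|D_zu|^2D_zu\rangle
  =-4\eps^\nu+2\nu\Delta_z\langle|D_zu|^2\rangle
  +2\langle D_zu\cdot D_zf^\nu\rangle .
\]
Let $S_0(s)$ be the average of $\langle|D_zu|^2D_zu\cdot z/s\rangle$ over
$|z|=s$. Integrate the identity over a ball of radius $s\le r=1/\kappa$. The
force is bounded, and $\nu|S_2'|\le2(\nu\eps^\nu S_2)^{1/2}$. So by
\eqref{upper} and \eqref{kappa2},
\[
  S_0(s)=-\tfrac43\eps^\nu s+O(\nu^{1/2}r^{1/3}+r^{4/3})
  =-\tfrac43\eps s+o(r).
\]
Incompressibility gives $(s^4S_3)'=3s^3S_0$. This is the relation between the
third order structure functions of a homogeneous isotropic field
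\cite[\S34]{LL}, applied to $u$ after a random translation and a random
orthogonal transformation. Integrating from $0$ to $r$ gives
$S_3(r)=-\frac45\eps r+o(r)$.

\emph{The limit.} By \eqref{NS}, each Fourier coefficient of $u^\nu$ is
Lipschitz in time, uniformly in $\nu$. By \eqref{upper},
$\limsup_{\nu\to0}\cE(\kappa)\le C\kappa^{-2/3}$ for each $\kappa$. Hence a
further subsequence converges strongly in $L^2$, and being bounded, also in
$L^3$. We can pass to the limit in the weak form of \eqref{NS}, in the energy
balance $\eps^\nu=\langle f^\nu\cdot u^\nu\rangle$, and in the ratios
\eqref{ratios} at fixed $\kappa$.
\end{proof}

\section{Conclusions}

Theorems \ref{thm:full} and \ref{thm:smooth} show that the zeroth law, the
five-thirds and two-thirds laws and the four-fifths law hold together for exact
solutions of the Navier--Stokes equations. They also settle how far an upper
bound on the inertial range, of the kind sought in \cite{BC}, can be improved.
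For time averaged spectra of bounded solutions with bounded forces, the energy
balance confines \eqref{K41} to $\kappa\le C\nu^{-3/4}$, and no smaller power of
$1/\nu$ will do.

Two classical scales appear in the construction. When the inertial range ends at
$\kappa_2$, the finest rows have wavenumber about $\kappa_2^{2/3}$. If
$\kappa_2$ is the Kolmogorov wavenumber $\nu^{-3/4}$, this is the Taylor
wavenumber $\nu^{-1/2}$, at which the viscous force on a vortex of unit speed is
of order one. This accounts for the exponent $3/(2m+4)$. The force $f_2$ that
maintains the rows does work $O(\nu^\delta)$. In the limit, all the dissipated
energy is supplied by the smooth force.

The constant $C_0$ in the theorems is arbitrary. Its universality therefore
cannot be deduced from the equations, the smoothness of the force, the zeroth
law and the four-fifths law. Nor does the construction explain why nature
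prefers the exponent $5/3$, which enters through the choice \eqref{gaps}. Our
flows are anisotropic and strongly intermittent, and we make no claim that they
are stable or typical.

It remains open whether the full inertial range occurs with forces bounded in
$C^\infty$, or with a single smooth force. Within the present approach, the
first of these would require vortices that make up their viscous losses by
drawing on the third velocity component.

\end{document}
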